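\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section} \numberwithin{thm}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Decay Of The False Vacuum]{Global Dynamics And Decay Of The False Vacuum For The Bistable Klein-Gordon Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\in\{3,4,5\}$ and consider the Klein-Gordon equation
\[
\partial_{tt}u-\Delta u+V'(u)=0
\]
with real data in $H^1\times L^2$. Here $0$ is a local minimum of $V$ (the false vacuum) but not the global one (the true vacuum). We prove, without symmetry and at every energy, that a solution either stays bounded in the energy space or converts the whole forward light cone to the true vacuum. The second behavior is the expansion at the speed of light described by Coleman \cite{coleman}, and it is stable. We decide from the data which behavior occurs below the ground state energy, and we prove a one-pass lemma slightly above it. The proof adapts the one-pass argument of \cite{roy}. There are two main differences. First, no solution blows up, so the concavity argument of \cite{paynesatt} has no counterpart. Second, the virial identity is replaced with a weighted hyperboloidal energy, which is almost monotone whatever the sign of $V$.
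\end{abstract}

\maketitle

\section{Introduction}

We study the real-valued solutions of
\begin{equation}\label{Eqn:KG}
\partial_{tt}u-\Delta u+V'(u)=0,\qquad (t,x)\in\R\times\R^d,\quad d\in\{3,4,5\},
\end{equation}
with $\vec u:=(u,\partial_tu)$ in $\HH:=H^1\times L^2$. Let $q:=\frac d{d-2}$ and $2^*:=2q$. The potential $V\in C^2(\R)$ is bistable in the following sense:
\begin{enumerate}
\item[(V1)] $V(0)=V'(0)=0$ and $V''(0)>0$;
\item[(V2)] $|V''(z)|\le C(1+|z|^{p-1})$ for some $1<p<2^*-1$;
\item[(V3)] $\liminf_{|z|\to\infty}V(z)>0$, $V_*:=\min V<0$, and $V$ has no negative critical value other than $V_*$.
\end{enumerate}
The main example is the tilted double well $V(z)=\frac12z^2-\frac\alpha3z^3+\frac14z^4$, $\alpha>3/\sqrt2$, in dimension three. All solutions are global, and they conserve the energy
\[
E(\vec u):=\int_{\R^d}\tfrac12|\partial_tu|^2+\tfrac12|\nabla u|^2+V(u)\,dx .
\]

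We recall the ground state. Let $G(f):=\|\nabla f\|_{L^2}^2$. Since $-V(z)\le C|z|^{2^*}$, there is $G_0\in(0,\infty)$ such that
\begin{equation}\label{Eqn:Sharp}
-\int_{\R^d}V(f)\,dx\le\frac{G_0}{2q}\Big(\frac{G(f)}{G_0}\Big)^q,\qquad f\in H^1,
\end{equation}
holds with the best constant. Equality is attained by a stationary solution $Q$ of \eqref{Eqn:KG}, called the ground state or the critical bubble \cite{cgm,berlions,brezlieb}. It satisfies $G(Q)=G_0$ and $E(Q,0)=E_0:=G_0/d$.

Equation \eqref{Eqn:KG} is the basic model for the decay of a metastable vacuum \cite{vko,coleman}. By continuing a Euclidean solution analytically, Coleman found a Lorentz invariant solution in which a bubble of true vacuum expands along a hyperboloid, the released energy going to its wall. It is commonly assumed that every supercritical bubble does the same. This is not obvious. The equation has no dissipation, so the released energy could heat the field and slow the wall, or leave a mixture of the two phases behind it.

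The rigorous results that we know are of a different nature. Shatah \cite{shatah} proved the instability of the ground state for general nonlinearities. Galv\~ao-Sousa and Jerrard \cite{galvaojerrard} derived the accelerated motion of the wall in a thin-wall limit, for prepared data and on bounded time intervals. Spreading theorems are classical for parabolic or damped equations, where the maximum principle or the dissipation is available \cite{aronwein,gallayjoly}. For focusing powers, the dynamics are classified below the ground state energy \cite{paynesatt,ibramasmnak} and slightly above it \cite{nakschlag,nakschlag2,roy}; see \cite{gomezkrieger,guonak} for recent developments and \cite{caz} for the boundedness of global solutions. In the Klein-Gordon results of this last group, the supercritical solutions blow up in finite time, which is impossible here. To our knowledge the long-time behavior of general supercritical solutions of \eqref{Eqn:KG} was open, even for radial data with negative energy. The goal of this paper is to determine it.

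We say that $u$ \textit{invades} if for every $0<\theta<1$
\begin{equation}\label{Eqn:Invade}
\lim_{t\to+\infty}\frac1{t^d}\int_{|x|<\theta t}\tfrac12|\partial_tu|^2+\tfrac12|\nabla u|^2+\big(V(u)-V_*\big)\,dx=0 .
\end{equation}
The three terms are nonnegative, and the property is invariant under translations in space and time. Our main result is the following.

\begin{thm}\label{Thm:Main}
Let $d\in\{3,4,5\}$ and assume {\rm(V1)--(V3)}. Let $u$ be a solution of \eqref{Eqn:KG} with data in $\HH$ and energy $E$.
\begin{enumerate}
\item[$(1)$] Exactly one of the following holds.
\begin{enumerate}
\item[(B)] $\sup_{t\ge0}\|\vec u(t)\|_\HH<\infty$. In this case $\liminf_{t\to\infty}G(u(t))\le dE$.
\item[(I)] $u$ invades. In this case there is $R>0$ such that, for all $t\ge2R$ and all unit vectors $\omega$, the set $\{x:\ x\cdot\omega>t-R,\ V(u(t,x))<0\}$ has positive measure.
\end{enumerate}
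The data for which {\rm(I)} holds form an open subset of $\HH$.

\item[$(2)$] Assume that $E<E_0$. Then $G(u(0))\ne G_0$. If $G(u(0))<G_0$ then {\rm(B)} holds in both time directions. If $G(u(0))>G_0$ then {\rm(I)} holds in both time directions.

\item[$(3)$] For every $\delta>0$ there is $\epsilon>0$, independent of $u$, with the following property. Assume that $E\le E_0+\epsilon^2$ and that
\[
G(u(t_1))\le G_0+\epsilon,\qquad G(u(t_2))\ge G_0+\delta
\]
for some $t_1<t_2$. Then $G(u(t))>G_0$ for all $t\ge t_2$, and $u$ invades. Moreover, a solution with $E\le E_0+\epsilon^2$ that does not invade satisfies $G(u(t))<G_0+\delta$ for all large $t$.
\end{enumerate}
\end{thm}

\begin{rem}
By $(2)$, the data $(Q(\cdot/\lambda),0)$ give a bounded solution if $\lambda<1$ and an invading one if $\lambda>1$. Every nonzero solution with $E\le0$ invades. This includes Coleman's solution, which has zero energy, and hence all its small perturbations in $\HH$. In case {\rm(I)} the region $|x|>\theta t$ carries the energy $(|V_*|+o(1))\,|B(0,\theta t)|$ for every $\theta<1$. So, to leading order, all the released energy travels with the wall.
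\end{rem}

\begin{rem}
We do not prove that bounded solutions scatter or resolve into solitons. The convergence \eqref{Eqn:Invade} is an average at scale $t$, and it does not exclude localized excitations of the true vacuum. The restriction on $d$ comes from \eqref{Eqn:Beta} below.
\end{rem}

We now describe the proof and the plan of the paper.

We follow the scheme of Nakanishi and Schlag \cite{nakschlag}, which combines an \textit{ejection lemma} with a \textit{one-pass lemma}, in the form used by Roy \cite{roy}. Two features of \cite{roy} are our starting point. The virial identity is integrated in a light cone whose vertex lies at an adjustable distance $m$ in the past, the exterior being handled by small data theory. When this gives only an averaged estimate, the return is excluded by showing that the energy which still matters has dropped below the threshold. In \cite{roy} the drop is obtained by removing a bubble, as in \cite{bourg}.

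Here the drop is produced by the geometry of the cone. Along the hyperboloids centered at the vertex, the energy per comoving volume decreases for any potential. We show that it still decreases, up to an exterior error, after multiplication by a weight which decays fast enough to be integrable. This gives a functional $\Phi$ which is bounded from below (Proposition \ref{Prop:Mono}). If $\Phi$ becomes negative, then the dissipation forces $u$ to be asymptotically a single vacuum in the cone, and this vacuum is the true one (Proposition \ref{Prop:Invade}). Otherwise $G(u)\le dE$ on average (Proposition \ref{Prop:Average}). We upgrade this average to a uniform bound by separating the bubbles of $u$ and testing each of them against null hyperplanes (Propositions \ref{Prop:Null} and \ref{Prop:Bounded}).

The \textit{ejection lemma} (Proposition \ref{Prop:Eject}) shows that a solution which leaves the barrier $G=G_0$ from a distance $k$ loses an amount of $\Phi$ of order $k$. Its initial excess is only of order $k^2$. The \textit{one-pass lemma} (Proposition \ref{Prop:OnePass}) shows that $\Phi$ is then too small for a return. Neither lemma needs the uniqueness or the nondegeneracy of $Q$.

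Several ingredients are borrowed. Hyperboloidal energies go back to \cite{klain}, and Lyapunov functionals in cones are central in blow-up theory \cite{antmerle,ksv}. Absorbing the flux created by a weight into the dissipation is a standard device for extended dissipative systems \cite{gallayslij}. Lemma \ref{Lem:Allard} is a version of the constancy lemma of \cite{allard}. A bound like the one in (B) appears in \cite{dkm} for the energy-critical wave equation. The idea that an outgoing virial can offset an excess of energy appears in \cite{duyroud}.

Section \ref{Sec:Notation} fixes the notation. Section \ref{Sec:Main} states the propositions and derives the theorem from them. The remaining sections contain their proofs.

\section{Notation}\label{Sec:Notation}

\subsection{General notation}

The positive constants $c$, $C$ depend only on $d$ and $V$ unless a subscript says otherwise. We write $\|\vec f\|_\HH^2:=\int|\nabla f_1|^2+f_1^2+f_2^2$ and $\partial u:=(\partial_tu,\nabla u)$. We use the densities
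\[
e:=\tfrac12|\partial u|^2+V(u),\qquad \ell:=e-|\partial_tu|^2,\qquad \varrho:=|\partial u|^2+u^2+|V(u)| .
\]
By (V1)--(V3) we have $V(z)\ge-Cz^2$ and, for $r\in\{p+1,2^*\}$,
\begin{equation}\label{Eqn:V}
V(z)\ge cz^2-C|z|^r,\qquad |V(z)|\le C(z^2+|z|^r).
\end{equation}
Hence, by the Sobolev inequality,
\begin{equation}\label{Eqn:NormG}
\|\vec f\|_\HH^2\le C\big(|E(\vec f)|+G(f_1)^q\big).
\end{equation}

\subsection{The Cauchy problem}

We use the standard subcritical theory \cite{ginvelo,ginvelo2}. For data in $\HH$ there is a unique solution with $\vec u\in C(\R,\HH)$ and $u\in L^{2^*-1}_{loc}(\R,L^{2(2^*-1)})$. It depends continuously on the data and propagates with speed at most one. On $[-T,T]$ these two norms are bounded in terms of $T$ and $\|\vec u(0)\|_\HH$; this uses $V(z)\ge-Cz^2$ and Gronwall's lemma. Since $V'(u)\in L^1_{loc}(\R,L^2)$, the conservation laws
\begin{equation}\label{Eqn:Laws}
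\partial_te=\dv(\partial_tu\,\nabla u),\qquad \partial_t(\partial_tu\,\nabla u)=\dv(\nabla u\otimes\nabla u)-\nabla\ell
\end{equation}
hold in the sense of distributions. They may be tested against bounded Lipschitz weights.

The flow is weakly continuous: if $\vec u_n(0)\rightharpoonup\vec v(0)$ in $\HH$ then $\vec u_n(t)\rightharpoonup\vec v(t)$ for all $t$. Indeed the above bounds and Rellich's theorem allow us to pass to the limit in the equation, and the limit lies in the uniqueness class.

By \eqref{Eqn:V}, $E(\vec f)$ is comparable to $\|\vec f\|_\HH^2$ near $0$. So small data satisfy $\|\vec u(t)\|_\HH\le C\|\vec u(0)\|_\HH$ for all $t$. For $m\ge16$ let
\[
\eta:=\int_{|x|>m/16}\big(|\partial u|^2+u^2\big)(0,x)\,dx .
\]
We cut off the data and use the finite speed of propagation. This gives $\eta_0>0$ such that, if $\eta<\eta_0$,
\begin{equation}\label{Eqn:Ext}
\int_{|x|>t+m/8}\varrho(t,x)\,dx\le C\eta,\qquad t\ge0 .
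\end{equation}

\subsection{Functionals}

Let
\[
h(G):=\frac G2-\frac{G_0}{2q}\Big(\frac G{G_0}\Big)^q,\qquad Z(f):=\int V(f)\,dx+\frac{G_0}{2q}\Big(\frac{G(f)}{G_0}\Big)^q .
\]
The function $h$ is concave, with maximum $h(G_0)=E_0$. By \eqref{Eqn:Sharp} we have $Z\ge0$, and
\begin{equation}\label{Eqn:Split}
E(\vec f)=\tfrac12\|f_2\|_{L^2}^2+Z(f_1)+h(G(f_1)).
\end{equation}
For a solution $u$ we write $\kappa(t):=G(u(t))-G_0$.

Let $\mathcal Z$ be the set of Lipschitz nondecreasing functions $\zeta:\R\to[0,1]$. The null flux of $u$ is
\[
\mathcal F(u):=\sup_{|\omega|=1,\ \zeta\in\mathcal Z}\ \int_0^\infty\!\!\int\zeta'(x\cdot\omega-t)\,|\partial_tu+\omega\cdot\nabla u|^2\,dx\,dt .
\]

\subsection{The weighted energy}

Since $d\in\{3,4,5\}$, we can fix $\beta$ with
\begin{equation}\label{Eqn:Beta}
\max(3,d-1)<\beta<2\sqrt d .
\end{equation}
Note that $0<d+1-\beta<2$. We call $(m,\Gamma)$ \textit{admissible} for $u$ if $m\ge16$, $\eta<\eta_0$ and $\Gamma\ge2$. For $t\ge0$ and $|x|<t+m$ let
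\[
\tau:=t+m,\qquad y:=\frac x\tau,\qquad \gamma:=\frac1{\sqrt{1-|y|^2}},\qquad s:=\frac\tau\gamma=\sqrt{\tau^2-|x|^2}.
\]
Let $\chi$ vanish on $[0,\frac14]$, be affine on $[\frac14,\frac12]$ and equal $1$ on $[\frac12,\infty)$. Let $\phi(\gamma):=\min(1,(\Gamma/\gamma)^\beta)$. We define
\[
W:=\chi(s/m)\,\phi(\gamma)\,\gamma^{d+1},\qquad \Phi(t):=\Big(\frac m\tau\Big)^d\int_{|x|<\tau}W\,\big(e+\partial_tu\;y\cdot\nabla u\big)\,dx ,
\]
and we set $W=0$ for $|x|\ge\tau$. The following facts are elementary:
\begin{align}
&|x|\le t+m/2\ \Longrightarrow\ \chi(s/m)=1,\quad \gamma^2\le2\tau/m,\quad W\ge\gamma^{d+1-\beta};\label{Eqn:Inner}\\
&W\ne0\ \Longrightarrow\ \gamma\le4\tau/m,\quad W\le\min\big(\gamma^{d+1},\Gamma^\beta\gamma^{d+1-\beta}\big).\label{Eqn:Supp}
\end{align}
The function $\overline W(y):=\Gamma^\beta\gamma^{d+1-\beta}$ is integrable on the unit ball, because $\beta>d-1$. Since $|y|<1$ we have $e+\partial_tu\,y\cdot\nabla u\ge V(u)$. Hence
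\begin{equation}\label{Eqn:Lower}
\Phi(t)\ge m^d\int_{|y|<1}\overline W(y)\min\big(V(u(t,\tau y)),0\big)\,dy\ge m^dV_*\|\overline W\|_{L^1}.
\end{equation}

\section{Proof of Theorem \ref{Thm:Main}}\label{Sec:Main}

We first state the propositions. The first one, proved in Section \ref{Sec:Mono}, is the monotonicity formula.

\begin{prop}\label{Prop:Mono}
There is $C_*>0$ with the following property. If $(m,\Gamma)$ is admissible, then there is a function $\mathcal D\ge0$ such that
\begin{equation}\label{Eqn:Mono}
\Phi(t')+\int_t^{t'}\mathcal D\le\Phi(t)+C_*\Gamma^3\eta,\qquad 0\le t\le t'.
\end{equation}
If $2\tau\le\Gamma^2m$ then
\begin{equation}\label{Eqn:DissSharp}
\mathcal D(t)\ge\frac{m^d}{\tau^{d+1}}\Big(\max\big(\|\nabla u(t)\|_{L^2}^2,\|\partial_tu(t)\|_{L^2}^2\big)-C\eta\Big).
\end{equation}
If $\theta<1$ and $t$ is large then
\begin{equation}\label{Eqn:DissLoc}
\mathcal D(t)\ge c_\theta\frac{m^d}{\tau^{d+1}}\int_{|x|<\theta\tau}|\partial u|^2\,dx .
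\end{equation}
\end{prop}

The next two propositions, proved in Section \ref{Sec:Invade}, are organized around the condition
\begin{equation}\label{Eqn:Crit}
\Phi(t_0)<-C_*\Gamma^3\eta\quad\text{for some admissible $(m,\Gamma)$ and some $t_0\ge0$.}
\end{equation}

\begin{prop}\label{Prop:Invade}
If \eqref{Eqn:Crit} holds then $u$ invades.
\end{prop}

\begin{prop}\label{Prop:Average}
If \eqref{Eqn:Crit} fails then
\begin{equation}\label{Eqn:Average}
\liminf_{t\to\infty}G(u(t))\le dE,\qquad \limsup_{T\to\infty}\frac1T\int_0^TG(u(t))\,dt\le2^{d+1}E .
\end{equation}
\end{prop}

The next two propositions are proved in Section \ref{Sec:Bounded}. The first one detects invasion in a way that survives weak limits.

\begin{prop}\label{Prop:Null}
If $\liminf_{t\to\infty}\|\vec u(t)\|_\HH<\infty$ then $\mathcal F(u)<\infty$. If $u$ invades then $\mathcal F(u)=\infty$, and the second assertion of {\rm(I)} holds.
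\end{prop}

\begin{prop}\label{Prop:Bounded}
If $u$ does not invade then $\sup_{t\ge0}\|\vec u(t)\|_\HH<\infty$.
\end{prop}

The next proposition, proved in Section \ref{Sec:Var}, gives variational estimates near the barrier.

\begin{prop}\label{Prop:Var}
There is $k_0>0$ with the following property. Let $0<k\le k_0$. Assume that $E(\vec f)\le E_0+k^2$ and $|G(f_1)-G_0|\le k$. Then $\|\vec f\|_\HH\le C$ and $\|f_2\|_{L^2}\le Ck$. Moreover there is $x_*\in\R^d$ such that $\|f_1\|_{L^{2^*}(B(x_*,1))}\ge c$ and
\begin{equation}\label{Eqn:Tail}
\int_{|x-x_*|>R}f_2^2+|\nabla f_1|^2+f_1^2+|V(f_1)|\,dx\le C\big(k^2+e^{-R/C}\big),\qquad R\ge0 .
\end{equation}
\end{prop}

The last two propositions are the ejection lemma and the one-pass lemma. They are proved in Section \ref{Sec:OnePass}.

\begin{prop}\label{Prop:Eject}
For every small $\delta>0$ there is $c_\delta>0$ with the following property. Let $0<k<\delta/2$ and $m:=1/k$. Assume that $E\le E_0+k^2$, $\kappa(0)=k$, $\kappa(t_2)=\delta$ with $t_2>0$, and $k\le\kappa\le\delta$ on $[0,t_2]$. Then
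\[
\int_0^{\min(t_2,m)}\frac{m^d}{\tau^{d+1}}\,\kappa(t)\,dt\ge c_\delta k .
\]
\end{prop}

\begin{prop}\label{Prop:OnePass}
For every $\delta>0$ there is $0<\epsilon<1/d$ with the following property. If $E\le E_0+\epsilon^2$, $t_1<t_2$, $\kappa(t_1)\le\epsilon$ and $\kappa(t_2)\ge\delta$, then $\kappa>0$ on $[t_2,\infty)$ and $u$ invades.
\end{prop}

We now derive Theorem \ref{Thm:Main}.

If $u$ invades, then $|u(t)|\ge c$ on a set of measure at least $ct^d$ for large $t$. So $G(u(t))\to\infty$ by the Sobolev inequality. Thus (B) and (I) exclude each other, and Propositions \ref{Prop:Invade} and \ref{Prop:Average} show that $u$ invades if and only if \eqref{Eqn:Crit} holds. For fixed $(m,\Gamma,t_0)$, both $\eta$ and $\Phi(t_0)$ are continuous functions of the data. Hence \eqref{Eqn:Crit} is an open condition. The rest of $(1)$ follows from Propositions \ref{Prop:Average}, \ref{Prop:Null} and \ref{Prop:Bounded}.

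Let $E<E_0$. By \eqref{Eqn:Split}, $h(G(u(t)))<h(G_0)$, so $\kappa$ never vanishes. If $\kappa<0$ then $u$ is bounded by \eqref{Eqn:NormG}. If $\kappa>0$ then $G(u(t))>dE_0>dE$ for all $t$. So (B) fails and $u$ invades. The same applies to $u(-t,x)$. This proves $(2)$.

The first assertion of $(3)$ is Proposition \ref{Prop:OnePass}. If $E\le E_0+\epsilon^2$ and $u$ does not invade, then $\liminf\kappa\le d\epsilon^2<\epsilon$ by $(1)$. Choose $t_1$ with $\kappa(t_1)\le\epsilon$. By the first assertion, $\kappa<\delta$ on $(t_1,\infty)$. \qed

\section{Proof of Proposition \ref{Prop:Mono}}\label{Sec:Mono}

Let $S:=\tau\partial_t+x\cdot\nabla$. From \eqref{Eqn:Laws} we get the dilation identity
\[
\partial_t\big(\partial_tu\,Su+\tau\ell\big)-\dv\big(Su\,\nabla u-x\,\ell\big)=|\partial_tu|^2-|\nabla u|^2+(d+1)\ell .
\]
Let $w:=\tau^{-d-1}W=\chi(s/m)\phi(\gamma)s^{-d-1}$. On bounded time intervals $w$ is Lipschitz and compactly supported. Since $\Phi=m^d\int w\,(\partial_tu\,Su+\tau\ell)\,dx$, we obtain
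\begin{multline}\label{Eqn:PhiPrime}
m^{-d}\Phi'=\int w\big(|\partial_tu|^2-|\nabla u|^2\big)+\big(Sw+(d+1)w\big)\ell\\
+\big(\partial_tw\,\partial_tu-\nabla w\cdot\nabla u\big)Su\,dx .
\end{multline}
Let $\partial_ru$ and $\nabla^\perp u$ be the radial and angular parts of $\nabla u$. Let
\[
a:=\gamma\big(\partial_tu+|y|\partial_ru\big),\qquad b:=\gamma\big(|y|\partial_tu+\partial_ru\big).
\]
Then $Su=sa$, $Ss=s$, $S\gamma=0$, and
\begin{gather*}
|\partial_tu|^2-|\nabla u|^2=a^2-b^2-|\nabla^\perp u|^2,\\
\partial_ts\,\partial_tu-\nabla s\cdot\nabla u=a,\qquad \partial_t\gamma\,\partial_tu-\nabla\gamma\cdot\nabla u=-\gamma|y|\,b/s .
\end{gather*}
We insert this in \eqref{Eqn:PhiPrime}. The term $\ell$, which contains the potential, cancels except where $\chi'\ne0$. We find $\Phi'=-\mathcal D+\mathcal E$ with
\begin{align*}
\mathcal D&:=m^d\int w\Big(da^2+b^2+|\nabla^\perp u|^2+\frac{\gamma\phi'(\gamma)}{\phi(\gamma)}\,|y|\,ab\Big)dx,\\
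\mathcal E&:=m^{d-1}\int\chi'(s/m)\,\phi(\gamma)\,s^{-d}\,(a^2+\ell)\,dx .
\end{align*}

\textit{The dissipation.} We have $|\gamma\phi'/\phi|\le\beta$ and $|ab|\le(da^2+b^2)/(2\sqrt d)$. As $\beta<2\sqrt d$, the bracket in $\mathcal D$ is at least $c\,(da^2+b^2+|\nabla^\perp u|^2)$. In particular $\mathcal D\ge0$.

Next, $\partial_tu=\gamma(a-|y|b)$ and $\partial_ru=\gamma(b-|y|a)$. The Cauchy-Schwarz inequality and $1+|y|^2\le\gamma^2$ give
\begin{equation}\label{Eqn:Frame}
\max\big(|\partial_tu|^2,|\nabla u|^2\big)\le\gamma^4\big(da^2+b^2+|\nabla^\perp u|^2\big).
\end{equation}
For large $t$ the ball $|x|<\theta\tau$ lies in the region \eqref{Eqn:Inner}, where $w\ge\tau^{-d-1}$. This proves \eqref{Eqn:DissLoc}.

Assume that $2\tau\le\Gamma^2m$. By \eqref{Eqn:Inner}, in the region $|x|<t+m/2$ we have $\phi=1$, $\phi'=0$ and $w=\tau^{-d-1}\gamma^{d+1}\ge\tau^{-d-1}\gamma^4$. Hence \eqref{Eqn:Frame} and \eqref{Eqn:Ext} give \eqref{Eqn:DissSharp}.

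\textit{The error.} Where $\chi'(s/m)\ne0$ we have $m/4\le s\le m/2$. So $|x|\ge\tau-s\ge t+m/2$ and $2\tau/m\le\gamma\le4\tau/m$. Also $|a^2+\ell|\le C\gamma^2\varrho$. By \eqref{Eqn:Ext} and $\beta>3$,
\[
\int_0^\infty|\mathcal E|\,dt\le C\eta\int_1^\infty\sigma^2\min\big(1,(\Gamma/\sigma)^\beta\big)\,d\sigma\le C_*\Gamma^3\eta .
\]
This proves \eqref{Eqn:Mono}. \qed

\section{Proof of Propositions \ref{Prop:Invade} and \ref{Prop:Average}}\label{Sec:Invade}

Let $\mathcal C:=\{\xi=(\xi_0,\xi')\in\R\times\R^d:\ |\xi'|<\xi_0\}$. Fix $\zeta_0\in C_c^\infty(\mathcal C)$ with $\zeta_0\ge0$ and $\int\zeta_0=1$. The following lemma will rule out a fine mixture of the two phases.

\begin{lem}\label{Lem:Allard}
Let $f_n,g_n^{jl}\in L^1_{loc}(\mathcal C)$ satisfy $\partial_jf_n=\sum_{l=0}^d\partial_lg_n^{jl}$ for $0\le j\le d$. Assume that $g_n^{jl}\to0$ in $L^1_{loc}(\mathcal C)$, and let $\mu_n:=\int f_n\zeta_0$. Then $f_n-\mu_n\to0$ in the sense of distributions and locally in measure.
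\end{lem}

\begin{proof}
If $\varphi\in C_c^\infty(\mathcal C)$, then $\varphi-\zeta_0\int\varphi$ is the divergence of a vector field in $C_c^\infty(\mathcal C)$. This gives the first convergence.

Let $B$ be a ball whose double is relatively compact in $\mathcal C$. After mollifying at a small enough scale, depending on $n$, we may assume that $f_n$ and $g_n^{jl}$ are smooth on $2B$. Let $\zeta\in C_c^\infty(2B)$ equal $1$ on $B$. Let $\psi_n:=\sum_{j,l}\partial_j\partial_l\Delta_\xi^{-1}(\zeta g_n^{jl})$, where $\Delta_\xi$ is the Laplacian of $\R^{d+1}$. By duality $\psi_n\to0$ in the sense of distributions. By the weak $(1,1)$ bound for Calder\'on-Zygmund operators, $\psi_n\to0$ in measure. The function $f_n-\mu_n-\psi_n$ is harmonic in $B$ and tends to $0$ in the sense of distributions. Hence it tends to $0$ locally uniformly in $B$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:Invade}}

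By \eqref{Eqn:Crit} and \eqref{Eqn:Mono}, there is $\alpha>0$ such that $\Phi(t)\le-\alpha$ for all $t\ge t_0$. By \eqref{Eqn:Mono} and \eqref{Eqn:Lower}, $\int_0^\infty\mathcal D<\infty$. For a function $F(t,x)$ let $F_\lambda(\xi):=F(\lambda\xi_0-m,\lambda\xi')$. Then \eqref{Eqn:DissLoc} gives
\begin{equation}\label{Eqn:KinZero}
\big(|\partial u|^2\big)_\lambda\to0\quad\text{in }L^1_{loc}(\mathcal C)\text{ as }\lambda\to\infty .
\end{equation}
Let $\lambda_n\to\infty$ and $f_n:=(V(u))_{\lambda_n}$. The laws \eqref{Eqn:Laws} express each first derivative of $V(u)$ as a space-time divergence of quadratic forms in $\partial u$. So Lemma \ref{Lem:Allard} applies, by \eqref{Eqn:KinZero}. Note that $\mu_n\ge V_*$.

\textit{The limit is negative.} By \eqref{Eqn:Lower}, for large $n$,
\[
-\alpha\ge m^d\int_1^2\!\!\int_{|y|<1}\overline W(y)\min\big(f_n(\xi_0,\xi_0y),0\big)\,dy\,d\xi_0 .
\]
Suppose that $\limsup\mu_n\ge0$. Along a subsequence, $\min(f_n,0)$ is then bounded and tends to $0$ locally in measure. Since $\overline W$ is integrable, the right-hand side tends to $0$, which is absurd. So, along a subsequence, $\mu_n\to\mu\in[V_*,0)$.

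\textit{The limit is a critical value.} The set $\{V\le0\}$ is compact. Let $\vartheta\in C_c^\infty(\R)$ be nonnegative and equal to $1$ on it, and let $g:=\vartheta V'\in C^1_c(\R)$. We multiply \eqref{Eqn:KG} by $g(u)$ and by a rescaled copy of $\zeta_0$, and we integrate by parts. This gives
\[
\int\zeta_0\,\big(g(u)V'(u)\big)_\lambda\,d\xi\le C\int_{\operatorname{supp}\zeta_0}\big(|\partial u|^2+\lambda^{-1}|\partial u|\big)_\lambda\,d\xi\to0 .
\]
We have $gV'\ge0$. If $\mu$ were not a critical value of $V$, then $gV'$ would have a positive lower bound on $\{|V-\mu|\le\nu\}$ for some $\nu>0$. This contradicts the convergence of $f_n$ to $\mu$ in measure. By (V3), $\mu=V_*$.

\textit{Conclusion.} The sequence $\lambda_n$ was arbitrary. So $(V(u))_\lambda\to V_*$ in the sense of distributions, and hence in $L^1_{loc}(\mathcal C)$ because $V\ge V_*$. With \eqref{Eqn:KinZero}, the density $\tilde e:=e-V_*$ satisfies $\tilde e_\lambda\to0$ in $L^1_{loc}(\mathcal C)$. Since $\tilde e\ge|\partial_tu||\nabla u|$, the first law in \eqref{Eqn:Laws} shows that its integral decreases in backward light cones. Thus
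\[
\int_{|\xi'|<\theta}\tilde e_\lambda(1,\xi')\,d\xi'\le\int_{|\xi'|<\theta+\sigma}\tilde e_\lambda(1-\sigma,\xi')\,d\xi',\qquad 0\le\sigma\le\frac{1-\theta}4 .
\]
After averaging in $\sigma$, the right-hand side is an integral over a compact subset of $\mathcal C$, so it tends to $0$. This is \eqref{Eqn:Invade}. \qed

\subsection{Proof of Proposition \ref{Prop:Average}}

Fix $L\ge2$ and $\Gamma:=\sqrt{2L}$. The pair $(m,\Gamma)$ is admissible for large $m$. Since \eqref{Eqn:Crit} fails, \eqref{Eqn:Mono} and \eqref{Eqn:DissSharp} give
\[
\int_0^{(L-1)m}\frac{m^d}{\tau^{d+1}}\,G(u(t))\,dt\le\Phi(0)+C\Gamma^3\eta .
\]
Let $m\to\infty$. Then $\eta\to0$. At $t=0$ we have $W\le4^{d+1}$, and $W\to1$, $y\to0$ pointwise. So $\Phi(0)\to E$ by dominated convergence.

Taking $L=2$ and $m=T$ gives the second estimate in \eqref{Eqn:Average}. For the first one, note that the weight $m^d\tau^{-d-1}$ has integral $(1-L^{-d})/d$ over $[0,(L-1)m]$, and that it tends to $0$ uniformly. Hence $(1-L^{-d})\liminf G(u(t))\le dE$. We let $L\to\infty$. \qed

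\section{Proof of Propositions \ref{Prop:Null} and \ref{Prop:Bounded}}\label{Sec:Bounded}

\subsection{Proof of Proposition \ref{Prop:Null}}

Let $|\omega|=1$, $X_\omega:=\partial_t+\omega\cdot\nabla$ and $e_\omega:=e+\partial_tu\;\omega\cdot\nabla u$. Then $V(u)\le e_\omega$ and $|e_\omega|\le\varrho$. For $\zeta\in\mathcal Z$, \eqref{Eqn:Laws} gives the flux identity for null hyperplanes:
\begin{equation}\label{Eqn:Null}
\frac d{dt}\int\zeta(x\cdot\omega-t)\,e_\omega\,dx=-\int\zeta'(x\cdot\omega-t)\,|X_\omega u|^2\,dx .
\end{equation}
Hence $\mathcal F(u)\le\int\varrho(0)+\liminf_{t\to\infty}\int\varrho(t)$. This proves the first assertion.

Assume that $u$ invades. For large $\sigma$, let $\zeta$ increase linearly from $0$ to $1$ on $[-2\sigma,-\sigma]$. Let $B$ be the ball with center $-\frac32\sigma\omega$ and radius $\sigma/2$. We have $\zeta'(x\cdot\omega-t)=1/\sigma$ on $B+t\omega$, and $B+3\sigma\omega\subset\{|x|<2\sigma\}$. By \eqref{Eqn:Invade}, $\|u(3\sigma)\|_{L^2(B+3\sigma\omega)}\ge c\sigma^{d/2}$ for large $\sigma$, uniformly in $\omega$. Integrating $X_\omega u$ along the lines $t\mapsto(t,x+t\omega)$, $x\in B$, we get
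\[
\int_0^{3\sigma}\!\!\int\zeta'(x\cdot\omega-t)|X_\omega u|^2\,dx\,dt\ge\frac{\big(c\sigma^{d/2}-\|u(0)\|_{L^2}\big)^2}{3\sigma^2}.
\]
The right-hand side tends to infinity with $\sigma$. So $\mathcal F(u)=\infty$.

Now fix $\sigma$ so large that the right-hand side exceeds $\int\varrho(0)$. By \eqref{Eqn:Null}, $\int\zeta(x\cdot\omega-t)V(u)\,dx<0$ for all $t\ge3\sigma$ and all $\omega$. This is the second assertion of (I), with $R=2\sigma$. \qed

\subsection{Proof of Proposition \ref{Prop:Bounded}}

By Propositions \ref{Prop:Invade} and \ref{Prop:Average}, every solution that does not invade satisfies \eqref{Eqn:Average}. In particular $E\ge0$. By \eqref{Eqn:NormG} and Proposition \ref{Prop:Null}, $\mathcal F(u)<\infty$.

\textit{Good and bad cubes.} We tile $\R^d$ with the unit cubes of the lattice $\mathbb Z^d$. By \eqref{Eqn:V} and the Sobolev inequality on a cube $K$,
\[
\int_K\tfrac14|\nabla f|^2+V(f)\,dx\ge\big(c-C\|f\|_{L^{p+1}(K)}^{p-1}\big)\|f\|_{H^1(K)}^2 .
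\]
So there is $\eta_1>0$ such that the left-hand side is nonnegative if $\|f\|_{L^{p+1}(K)}\le\eta_1$. We call $K$ \textit{bad} for $f$ if $\|f\|_{L^{p+1}(K)}>\eta_1$. If $f_1$ has $N$ bad cubes then
\begin{equation}\label{Eqn:Count}
\tfrac14G(f_1)\le E(\vec f)+|V_*|N .
\end{equation}
Choose $\eta_2>0$ such that a solution $v$ with $\|\vec v(0)\|_\HH<\eta_2$ satisfies $\|v(t)\|_{L^{p+1}}<\eta_1$ for all $t$.

\textit{Setting.} Suppose that $u$ is unbounded on $[0,\infty)$. Let $A>\|\vec u(0)\|_\HH$ be a large number, to be chosen in terms of $E$. Choose $t_n'>0$ with $\|\vec u(t_n')\|_\HH\to\infty$. Let $t_n$ be the last time before $t_n'$ at which $\|\vec u\|_\HH=A$. The bounds on finite time intervals show that $t_n'-t_n\to\infty$. Hence $u_n:=u(t_n+\cdot)$ satisfies $\|\vec u_n(0)\|_\HH=A$ and
\begin{equation}\label{Eqn:Stay}
\liminf_{n\to\infty}\|\vec u_n(t)\|_\HH\ge A\quad\text{for every }t\ge0 .
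\end{equation}

\textit{Separation of the bubbles.} Consider a subsequence and points $x_n^1,\dots,x_n^J\in\mathbb Z^d$ such that $|x_n^j-x_n^l|\to\infty$ for $j\ne l$ and
\[
\vec u_n(0,\cdot+x_n^j)\rightharpoonup\vec v^{\,j}(0),\qquad \|\vec v^{\,j}(0)\|_\HH\ge\eta_2 .
\]
Necessarily $J\le A^2/\eta_2^2$. We choose the subsequence and the points so that $J\ge0$ is maximal. Let $v^j$ be the solution with data $\vec v^{\,j}(0)$.

Fix $t\ge0$. We claim that, for large $n$, all the bad cubes of $u_n(t)$ stay within a bounded distance of the points $x_n^j$. If not, along a subsequence there are bad cubes with corners $z_n$ such that $|z_n-x_n^j|\to\infty$ for all $j$. We may assume that $\vec u_n(0,\cdot+z_n)\rightharpoonup\vec v(0)$. By maximality $\|\vec v(0)\|_\HH<\eta_2$. But weak continuity and Rellich's theorem give $\|v(t)\|_{L^{p+1}}\ge\eta_1$. This contradicts the choice of $\eta_2$.

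Near $x_n^j$, the same two tools show that for large $n$ a bad cube corresponds to a cube $K$ with $\|v^j(t)\|_{L^{2^*}(K)}\ge\eta_1$. So, for large $n$, the number of bad cubes of $u_n(t)$ is at most
\begin{equation}\label{Eqn:Bad}
C\sum_j\|v^j(t)\|_{L^{2^*}}^{2^*}\le C\Big(\sum_jG(v^j(t))\Big)^q .
\end{equation}

Next we apply the claim at $t=0$. Outside large boxes of fixed size centered at the $x_n^j$, every cube carries nonnegative energy. In the boxes we use weak lower semicontinuity and Rellich's theorem. Letting the size of the boxes tend to infinity, we obtain $\sum_jE(\vec v^{\,j})\le E$.

\textit{No bubble invades.} The set $\mathcal Z$ is invariant under translations, so $\mathcal F(u_n(\cdot,\cdot+x_n^j))\le\mathcal F(u)$. By weak continuity and Fatou's lemma, $\mathcal F(v^j)\le\mathcal F(u)<\infty$. By Proposition \ref{Prop:Null}, $v^j$ does not invade. So each $v^j$ satisfies \eqref{Eqn:Average}. Summing over $j$, we find $t_*\ge0$ with
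\[
\sum_jG(v^j(t_*))\le2^{d+1}E+1 .
\]
By \eqref{Eqn:Bad}, \eqref{Eqn:Count} and \eqref{Eqn:NormG}, we have $\|\vec u_n(t_*)\|_\HH\le A_0$ for large $n$. Here $A_0$ depends on $E$ but not on $A$. Choosing $A>A_0$ contradicts \eqref{Eqn:Stay}. \qed

\section{Proof of Proposition \ref{Prop:Var}}\label{Sec:Var}

Write $f:=f_1$. Since $h(G(f))\ge E_0-Ck^2$, \eqref{Eqn:Split} gives $E(\vec f)>0$ and
\[
\|f_2\|_{L^2}^2+Z(f)\le Ck^2 .
\]
By \eqref{Eqn:NormG}, $\|\vec f\|_\HH\le C$. Moreover $-\int V(f)\ge c$ if $k_0$ is small, so $\|f\|_{L^{2^*}}\ge c$. Covering $\R^d$ by unit balls with bounded overlap, we get
\[
c\le\|f\|_{L^{2^*}}^{2^*}\le C\|f\|_{H^1}^2\sup_{x}\|f\|_{L^{2^*}(B(x,1))}^{2^*-2}.
\]
This gives the point $x_*$. We may assume that $x_*=0$.

Let $n(R):=\int_{|x|>R}|\nabla f|^2+f^2$. For $R\ge1$ let $\nu:=n(R)-n(R+1)$. Write $f=f_{in}+f_{out}$, where $f_{in}$ is $f$ multiplied by a $1$-Lipschitz cutoff equal to $1$ for $|x|\le R$ and to $0$ for $|x|\ge R+1$. By the Sobolev inequality on the annulus, whose constant is uniform in $R\ge1$,
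\[
\big|G(f)-G(f_{in})-G(f_{out})\big|+\Big|\int V(f)-V(f_{in})-V(f_{out})\,dx\Big|\le C\nu .
\]
We have $c\le G(f_{in})\le C$ and $G(f_{out})\le C$. Since $q>1$, this implies
\[
\big(G(f_{in})+G(f_{out})\big)^q\ge G(f_{in})^q+G(f_{out})^q+c\,G(f_{out}).
\]
Hence $Z(f)\ge Z(f_{in})+Z(f_{out})+c\,G(f_{out})-C\nu$. As $Z\ge0$, we get $Z(f_{out})+G(f_{out})\le C(k^2+\nu)$. By \eqref{Eqn:V}, $\|f_{out}\|_{L^2}^2\le C(Z(f_{out})+G(f_{out})^q)$. Therefore
\[
n(R+1)\le C\big(k^2+n(R)-n(R+1)\big),
\]
that is, $n(R+1)\le\frac C{C+1}(n(R)+k^2)$. Iterating gives $n(R)\le C(k^2+e^{-R/C})$. The term $|V(f)|$ in \eqref{Eqn:Tail} is estimated by \eqref{Eqn:V} and the Sobolev inequality for $f_{out}$. \qed

\section{Proof of Propositions \ref{Prop:Eject} and \ref{Prop:OnePass}}\label{Sec:OnePass}

\subsection{Proof of Proposition \ref{Prop:Eject}}

If $t_2\ge m$, then $\kappa\ge k$ on $[0,m]$ and the integral is at least $(1-2^{-d})k/d$.

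Assume that $t_2<m$. Let $t'$ be the last time before $t_2$ with $\kappa(t')=\delta/2$. We apply Proposition \ref{Prop:Var} with $\delta$ in place of $k$. This gives $\|\vec u\|_\HH\le C$ and $\|\partial_tu\|_{L^2}\le C\delta$ on $[0,t_2]$. Since $p+1<2^*$, interpolation yields $\alpha\in(0,1)$ such that
\[
\Big|\int V(u(t_2))-V(u(t'))\,dx\Big|\le C\|u(t_2)-u(t')\|_{L^2}^\alpha\le C(t_2-t')^\alpha .
\]
Now $G(u)=2E-\|\partial_tu\|_{L^2}^2-2\int V(u)$. So $\delta/2\le C\delta^2+C(t_2-t')^\alpha$, and $t_2-t'\ge c\,\delta^{1/\alpha}$ for small $\delta$. On $[t',t_2]$ we have $\kappa\ge\delta/2$ and $m^d\tau^{-d-1}\ge2^{-d-1}k$. The proposition follows. \qed

\subsection{Proof of Proposition \ref{Prop:OnePass}}

\ \smallskip

\textit{Setting.} We may assume that $\delta$ is small. We choose $k$ small in terms of $\delta$, and then $\epsilon<k$ small in terms of $k$. Decreasing $t_2$, we may assume that it is the first time after $t_1$ at which $\kappa=\delta$. We translate time so that $0$ is the last time before $t_2$ at which $\kappa=k$. We translate space so that Proposition \ref{Prop:Var} applies to $\vec u(0)$ with $x_*=0$.

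With $c_\delta$ as in Proposition \ref{Prop:Eject}, define $m$, $g$, $L$ and $\Gamma$ by
\[
m:=1/k,\qquad g:=c_\delta k,\qquad E_0L^{-d}=g/4,\qquad \Gamma:=\sqrt{2L}.
\]
For small $k$ we have $L\ge2$, and $\eta\le Ck^2$ by \eqref{Eqn:Tail}. So $(m,\Gamma)$ is admissible. Since $d\ge3$, we have $\Gamma^3\le C_\delta k^{-1/2}$. Therefore
\begin{equation}\label{Eqn:ErrSmall}
\Gamma^3\eta\le C_\delta k^{3/2}.
\end{equation}

\textit{The value of $\Phi$ on the barrier.} Let $t\ge0$ and $k'\le k$. Assume that Proposition \ref{Prop:Var} applies to $\vec u(t)$ with parameter $k'$ and with a center satisfying $|x_*|\le t+m/4$. Let $y_*:=x_*/\tau$ and $W_*:=W(t,x_*)$. We claim that
\begin{equation}\label{Eqn:Value}
\big|(\tau/m)^d\Phi(t)-W_*E\big|\le CW_*\big(|y_*|k+k^2\big)+C\big(k'^2+e^{-m/C}\big)\sup_xW(t,x).
\end{equation}
Let $r:=|x-x_*|$. By \eqref{Eqn:Tail}, the region $r>m/4$ contributes the last term.

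The region $r\le m/4$ satisfies \eqref{Eqn:Inner}. There we have $|y|\le|y_*|+kr$ and
\[
|\nabla\log W|\le(d+1)\gamma^2|y|/\tau\le Ck|y| .
\]
Hence $W\le CW_*$ and $|W-W_*|\le CW_*(|y_*|kr+k^2r^2)$. By \eqref{Eqn:Tail} and $k'm\le1$, we have $\int_{r\le m/4}(1+r^2)\varrho\,dx\le C$. Also $\|\partial_tu\|_{L^2}\le Ck$. Thus
\[
\int_{r\le m/4}|W-W_*||e|+W|y||\partial_tu||\nabla u|\,dx\le CW_*\big(|y_*|k+k^2\big),
\]
which proves \eqref{Eqn:Value}.

At $t=0$ we have $y_*=0$, $W_*=1$ and $W\le4^{d+1}$. So \eqref{Eqn:Value} with $k'=k$ gives
\begin{equation}\label{Eqn:Start}
\Phi(0)\le E_0+Ck^2 .
\end{equation}

\textit{The drop below the threshold.} Let $t\ge t_2$ be such that $\kappa\ge0$ on $[0,t]$. Let $\bar t:=\min(t,(L-1)m)$, so that $\bar t\ge\min(t_2,m)$. We use \eqref{Eqn:Mono}, and \eqref{Eqn:DissSharp} on $[0,\bar t\,]$ with $G(u)=dE_0+\kappa$. By Proposition \ref{Prop:Eject},
\[
\Phi(t)\le\Phi(0)-E_0\Big(1-\Big(\frac m{\bar t+m}\Big)^d\Big)-g+C\Gamma^3\eta .
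\]
We have $(m/(\bar t+m))^d\le(m/\tau)^d+L^{-d}$. By \eqref{Eqn:Start}, \eqref{Eqn:ErrSmall} and the choice of $L$, we get for small $k$
\begin{equation}\label{Eqn:Drop}
\Phi(t)\le E_0\,(m/\tau)^d-g/2 .
\end{equation}

\textit{No return.} Suppose that $\kappa$ vanishes after $t_2$, and let $t_3$ be the first such time. Then $E\ge E_0$ by \eqref{Eqn:Split}, and Proposition \ref{Prop:Var} applies to $\vec u(t_3)$ with parameter $\epsilon$. The norm of $u(t_3)$ in $L^{2^*}(B(x_*,1))$ is at least $c$, whereas $\eta\le Ck^2$. So \eqref{Eqn:Ext} forces $|x_*|\le t_3+m/8+1\le t_3+m/4$. Hence \eqref{Eqn:Value} holds at $t_3$ with $k'=\epsilon$.

By \eqref{Eqn:Inner}, $W_*\ge1+c|y_*|^2$. For small $k$ this gives
\[
W_*\big(E-C|y_*|k-Ck^2\big)\ge\big(1+c|y_*|^2\big)\big(E_0-C|y_*|k-Ck^2\big)\ge E_0-C'k^2 .
\]
By \eqref{Eqn:Supp}, $(m/\tau)^d\sup_xW\le C\Gamma^\beta$. Since $\Gamma$ is at most a power of $1/k$, we have $\Gamma^\beta(\epsilon^2+e^{-m/C})\le k^2$ if $k$ and then $\epsilon$ are small. We conclude that
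\[
\Phi(t_3)\ge E_0\,(m/\tau)^d-Ck^2 .
\]
Since $g=c_\delta k$, this contradicts \eqref{Eqn:Drop} for small $k$.

Hence $\kappa>0$ on $[t_2,\infty)$, and \eqref{Eqn:Drop} holds for all $t\ge t_2$. By \eqref{Eqn:ErrSmall}, for large $t$ we have $\Phi(t)\le-g/4<-C_*\Gamma^3\eta$. So \eqref{Eqn:Crit} holds, and $u$ invades by Proposition \ref{Prop:Invade}. \qed

\vspace{-\baselineskip}

\begingroup
\renewcommand{\refname}{References (continued)}
\endgroup

\end{document}
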